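\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\sz}{\mathsf{s}}
\newcommand{\eps}{\varepsilon}
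\newcommand{\dist}{\operatorname{dist}}

\title{Exponential Convergence of the Representability Hierarchy\\
in Gapped Fermion Phases of Any Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The G-, P-, Q-, $\mathrm T_1$- and $\mathrm T_2$-Conditions belong to the lowest levels of a hierarchy of necessary conditions for representability. We prove that, for lattice fermions in any dimension, level $k$ of this hierarchy gives the ground state energy per site with an error of at most $Ce^{-ck}$, uniformly in the size of the system, at every interior point of an invertible gapped phase. The interaction need not be weak. As a consequence, the ground state energy and the local reduced density matrices can be computed in polynomial time throughout these phases. An example shows that a spectral gap alone does not suffice.

\medskip\noindent
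Mathematics Subject Classification: Primary 81V70; Secondary 81V74, 82B10, 90C22.

\noindent
Keywords and Phrases: representability conditions, sums of squares, gapped phases.
\end{abstract}

\section{Introduction}

Consider fermions in localized orbitals on the sites of a torus $\Lambda=(\mathbb Z/L\mathbb Z)^d$. Their Hamiltonian, including a chemical potential, is an operator
\begin{equation}\label{Ham}
H=\sum_{x\in\Lambda}H_x
\end{equation}
on Fock space, where $H_x$ is an even polynomial in the creation and annihilation operators near $x$. By the Rayleigh--Ritz principle, the ground state energy $E$ is the minimum of $\omega(H)$ over all states $\omega$. Only a few reduced density matrices of $\omega$ enter $\omega(H)$. However, deciding whether given matrices come from a state is the representability problem \cite{Col,GP}, which is QMA-complete \cite{LCV}.

One therefore minimizes under necessary conditions only. Let $\cP_k$ be the space of polynomials of degree at most $k$ in the creation and annihilation operators. A linear functional $\omega$ on $\cP_{2k}$ fulfills the \emph{conditions of level $k$} if
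\begin{equation}\label{level}
\omega(1)=1,\qquad \omega(P^*P)\ge0\quad\text{for all }P\in\cP_k ,
\end{equation}
see, e.g., \cite{ME}. The minimum $E_k$ of $\omega(H)$ under \eqref{level} is a lower bound to $E$.

Bach, Kn\"orr and Menge \cite{BKM} identify level $2$ with the G-, P- and Q-Conditions. They prove that G and P already imply the correlation estimate of \cite{Bach}, which controls the error of the Hartree--Fock approximation. They also propose to go further with Erdahl's $\mathrm T_1$- and $\mathrm T_2$-Conditions \cite{Erd}, which are part of level $3$ and are remarkably accurate in computations \cite{Zhao}. Behind this lies the basic question of the method: how well does $E_k$ approximate $E$ if the system is arbitrarily large and $k$ does not grow with it?

We answer this question for insulators, under two hypotheses which are made precise in Section~\ref{sec:phases}. The Hamiltonian is \emph{invertible} if, after an auxiliary system has been added, it can be deformed into decoupled sites without closing the gap. This holds in the whole phase of any band insulator, including Chern insulators. It is \emph{stable} if its gap survives all sufficiently weak perturbations of finite range, that is, if it lies in the interior of its phase.

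\begin{thm}\label{main}
Let $d\ge1$, and let $H$ be an invertible and stable Hamiltonian of finite range with ground state $\Omega$. There are constants $C,c>0$ and $k_0$, independent of $\Lambda$, such that the following holds for all $k\ge k_0$.
\begin{itemize}
\item[(i)] $0\le E-E_k\le C e^{-ck}\,|\Lambda|$.
\item[(ii)] Let $\omega$ fulfill the conditions of level $k$, and let $\omega(H)\le E+\eps|\Lambda|$ with $\eps\ge0$. Then
\[
\frac1{|\Lambda|}\sum_{x}\big|\omega(A_x)-\langle\Omega|A_x\Omega\rangle\big|
\le C\big(\eps+e^{-ck}\big)^{1/2}
\]
for all even $A_x$ with $\|A_x\|\le1$ supported within distance $r$ of $x$. Here the constants may depend on $r$.
\item[(iii)] $H-E=\sum_xP_x$ with $P_x\ge0$ and $P_x\Omega=0$. Each $P_x$ is a sum of operators $P_{x,X}$, supported in connected sets $X\ni x$, such that $\sum_Xe^{c|X|}\|P_{x,X}\|\le C$.
\end{itemize}
\end{thm}

The proof uses only a part of \eqref{level}, consisting of $|\Lambda|$ matrix inequalities of size $e^{O(k)}$. This has an algorithmic consequence.

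\begin{cor}\label{poly}
Under the same hypotheses, $E$ and the ground state expectations of local observables can be computed to accuracy $\eps$ by semidefinite programming, in time polynomial in $|\Lambda|$ and $1/\eps$. The deformation into decoupled sites need not be known.
\end{cor}

Stability cannot be dropped. Theorem~\ref{counter} gives an invertible, uniformly gapped Hamiltonian in $d=2$ with $E-E_k\ge1$ for all $5\le k<L/4$.

Let us compare with earlier work. For arbitrary local Hamiltonians, cutting $\Lambda$ into cubes gives an error per site of order $k^{-1/d}$, see \cite{Eis,Kull}. Rates for general Pauli Hamiltonians are derived in \cite{ABRB,KLM}, and convergence guarantees for the related hierarchy of consistent marginals are studied in \cite{LRB}. Hastings \cite{H22,H24} showed that level $2$ misses second-order perturbation theory for fermions, whereas level $3$ reproduces the third order. Polynomial-time algorithms are known for gapped chains \cite{LVV} and at weak coupling \cite{BDL}. Following a given gapped path in $d\ge2$ by the method of \cite{Osb} takes quasi-polynomial time. To our knowledge, neither a size-independent exponential rate nor a polynomial-time algorithm was available throughout a gapped phase in $d\ge2$.

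Concerning (iii), Kitaev \cite[App.~D]{Kit} wrote every gapped Hamiltonian as a sum of quasi-local terms annihilating the ground state. Sengoku, Po and Watanabe \cite{SPW} point out that these terms need not be positive. Both papers give positive terms for free fermions. It is essential in (iii) that the decay is exponential in the number of sites of $X$. A ball of radius $r$ requires a level of order $r^d$, so exponential decay in the diameter would only give the rate $\exp(-ck^{1/d})$.

The proof has three steps. In Section~\ref{sec:stab}, stability is turned into a lower bound on the energy by the number of excitations. In Section~\ref{sec:sos}, such a bound near a product state is turned into a sum of squares. The cluster expansion used there adapts the method of Yarotsky \cite{Yar}. In Section~\ref{sec:conv}, a circuit of finite depth reduces the general case to this one.

Our theorem does not cover the unscreened Coulomb interaction of \cite{BKM}, metals, or phases with anyons. These remain open, and we make no attempt to compute the constants.

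\section{Local Operators and Gapped Phases}

All objects belong to a family of systems, for instance one for each $L$, whose index is suppressed. Constants in hypotheses and conclusions are independent of this index. The symbol $O(R^{-\infty})$ denotes a quantity bounded by $C_pR^{-p}$ for every $p$.

\subsection{Fock Space, Local Algebras and Slice Maps}

We use the maximum metric on $\Lambda$, with closed balls $B(x,r)$. Sites at distance one are adjacent. Each site carries at most $q$ orbitals, possibly none. For $X\subseteq\Lambda$, let $\cA_X$ be the algebra generated by the operators $c_i,c_i^*$ of the orbitals in $X$. The ordered products of distinct Majorana operators $c_i+c_i^*$ and $\mathrm i(c_i^*-c_i)$ are unitary and form a basis. We call them \emph{monomials}. An even element of $\cA_X$ commutes with $\cA_{X^c}$.

Suppose that the orbitals are divided into two groups, and let $\varphi$ be an even state of the second group. The \emph{slice map} $\bS_\varphi$ is the linear map given by $\bS_\varphi(AB)=\varphi(B)A$, where $A$ belongs to the first group and $B$ to the second.

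If $\varphi$ is pure, realize the Fock space as a tensor product. Let the annihilation operators of the second group act as $c_i\otimes1$ and those of the first as $\Sigma\otimes c_i$. Here $\Sigma$ is the parity operator, with its sign chosen so that $\Sigma\varphi=\varphi$. Then $\bS_\varphi$ is the partial expectation $\langle\varphi|\cdot|\varphi\rangle$. Inserting an orthonormal basis $(e_j)$ gives, for any operator $A$,
\begin{equation}\label{slice}
\bS_\varphi(A^*A)=\sum_jA_j^*A_j,\qquad A_j=\langle e_j|A|\varphi\rangle ,
\end{equation}
and the linear maps $A\mapsto A_j$ do not enlarge supports. Taking convex combinations, we see that every slice map is a positive unital contraction which preserves parity and does not enlarge supports.

We write $\bE_X$ for the slice map with the normalized trace on $X^c$. It deletes all monomials not supported in $X$. For even $A$, $\bE_XA$ is the average of $m^*Am$ over the monomials $m\in\cA_{X^c}$. Every slice map $\bS$ onto $\cA_X$ obeys $\|A-\bS A\|\le2\dist(A,\cA_X)$.

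\subsection{Connected Representability Conditions}

Let $\cV_{x,k}$ be the sum of the spaces $\cA_X$ over all connected $X\ni x$ with $|X|\le k$.

\begin{defn}
A linear functional $\omega$ on the span of $\bigcup_x\cV_{x,k}^*\cV_{x,k}$ fulfills the \emph{connected conditions of level $k$} if $\omega(1)=1$ and $\omega(P^*P)\ge0$ for all $x$ and all $P\in\cV_{x,k}$.
\end{defn}

Such an $\omega$ is a state on $\cA_X$ whenever $X$ is connected and $|X|\le k$. Since $\cV_{x,k}\subseteq\cP_{2qk}$, the conditions \eqref{level} of level $2qk$ imply the connected conditions of level $k$. We shall prove Theorem~\ref{main} for the connected conditions, which is therefore enough. The result remains true if further conditions satisfied by $\Omega$ are imposed, such as those fixing a conserved particle number.

\subsection{Hamiltonians and Phases}\label{sec:phases}

A Hamiltonian \eqref{Ham} has \emph{finite range} if the $H_x\in\cA_{B(x,r_0)}$ are even and self-adjoint, with $r_0$ and $\|H_x\|$ bounded by constants. Its \emph{gap} is the difference of its two lowest eigenvalues on Fock space, counted with multiplicity. A \emph{path} consists of Hamiltonians $H(s)$ of uniformly finite range whose terms are continuous and piecewise $C^1$ in $s$, with $\|\dot H_x(s)\|\le C$.

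\begin{defn}
$H$ is \emph{invertible} if there are a Hamiltonian $H'$ of finite range for a second set of orbitals on $\Lambda$, a constant $\gamma>0$, and a path $H(s)$, $0\le s\le1$, with gap at least $\gamma$, such that $H(1)=H+H'$ and $H_x(0)\in\cA_{\{x\}}$ for all $x$.
\end{defn}

\begin{defn}\label{defstable}
$H$ is \emph{stable} if for every $R$ there is a constant $\eta>0$ such that $H+\sum_xV_x$ has gap at least $\eta$ for all even self-adjoint $V_x\in\cA_{B(x,R)}$ with $\|V_x\|\le\eta$.
\end{defn}

\begin{rem}
Invertibility is a standard notion due to Kitaev, see \cite{KSY}. Suppose that a gapped path joins $H$ to a band insulator $\sum h_{ij}c_i^*c_j$ of finite range. Then $H$ is invertible. Indeed, let $H'$ be the second quantization of $-h$, and continue the path with the one-particle operators
\[
h_\theta=\begin{pmatrix}h\cos\theta&\sin\theta\\ \sin\theta&-h\cos\theta\end{pmatrix},
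\qquad h_\theta^2=h^2\cos^2\theta+\sin^2\theta,\qquad 0\le\theta\le\tfrac\pi2 .
\]
Weakly interacting band insulators are also stable, by \cite{DS,H19}, so Theorem~\ref{main} applies to them without further assumptions.
\end{rem}

\subsection{Local Families and Local Unitaries}

A family $A=(A_x)_{x\in\Lambda}$ of even operators is \emph{local} if $\|A_x\|\le C$ and $\dist(A_x,\cA_{B(x,r)})=O(r^{-\infty})$. If the family depends on parameters, these bounds are understood to be uniform. We also write $A$ for $\sum_xA_x$, and we put $\|A\|_\infty=\max_x\|A_x\|$. Slice maps preserve locality.

A \emph{local unitary} is a value $U(s)$, $0\le s\le1$, of the solution of $\dot U=\mathrm iD(s)U$, $U(0)=1$, where the generator $D(s)$ is a piecewise continuous self-adjoint local family.

A \emph{filter of width $\gamma$} is a real even Schwartz function $f$ such that $\hat f(\xi)=\int f(t)e^{\mathrm i\xi t}dt$ equals $1$ at $\xi=0$ and vanishes for $|\xi|\ge\gamma$. For a Hamiltonian $G$ we put
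\[
\cF_{G,f}(A)=\int f(t)\,e^{\mathrm itG}Ae^{-\mathrm itG}\,dt,\qquad
\cI_{G,f}(A)=\int f(t)\int_0^te^{\mathrm iuG}Ae^{-\mathrm iuG}\,du\,dt .
\]
If $G$ has gap at least $\gamma$ and normalized ground state $\Psi$, then
\begin{equation}\label{filter}
\cF_{G,f}(A)-A=\mathrm i[G,\cI_{G,f}(A)]=\cI_{G,f}(\mathrm i[G,A]),\qquad
\cF_{G,f}(A)\Psi=\langle\Psi|A\Psi\rangle\Psi .
\end{equation}

The three lemmas of this subsection are standard. We include proofs for the versions needed here.

\begin{lem}\label{LR}
Let $A$ and $D$ be local families.
\begin{itemize}
\item[(a)] For a local unitary $U$, the families $U^*A_xU$ and $UA_xU^*$ are local.
\item[(b)] If $G$ has finite range, then $\cF_{G,f}(A_x)$ and $\cI_{G,f}(A_x)$ are local.
\item[(c)] $\|[D,A_x]\|\le C\|D\|_\infty^{1/2}$. If $U,\tilde U$ are local unitaries with generators $D(s),\tilde D(s)$, then
\[
\|U^*A_xU-\tilde U^*A_x\tilde U\|\le C\sup_s\|D(s)-\tilde D(s)\|_\infty^{1/2}.
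\]
\end{itemize}
\end{lem}

\begin{proof}
We use the Lieb--Robinson bound for fermions \cite{NSY} in the following form. Let $F(r)=e^{-\mu r}(1+r)^{-p}$ with $\mu\ge0$ and $p>d$. Let $\tau_t$ be the evolution generated by even self-adjoint terms $\Phi_Z(t)\in\cA_Z$ with $\sum_{Z\ni y,z}\|\Phi_Z(t)\|\le CF(\dist(y,z))$. Then, for even $A\in\cA_X$ and any $B\in\cA_Y$ with $X\cap Y=\emptyset$,
\[
\|[\tau_t(A),B]\|\le Ce^{C|t|}\|A\|\|B\|\sum_{y\in X,\,z\in Y}F(\dist(y,z)).
\]
Apply this to $\bE_{B(x,r/2)}A_x$ and average over the monomials outside $B(x,r)$. This gives
\[
\dist\big(\tau_t(A_x),\cA_{B(x,r)}\big)\le O(r^{-\infty})+Ce^{C|t|}r^d\sum_{j\ge r/2}j^{d-1}F(j).
\]
A local generator, written as a telescoping sum over balls, satisfies the hypothesis with $\mu=0$ and every $p$. So does the time-reversed generator. This proves (a). For (b), take $\mu=1$ and split the time integral at $|t|=cr$ with small $c$.

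For (c), observe that $\|[D_y,A_x]\|$ is bounded both by $C\|D\|_\infty$ and by $C(1+\dist(x,y))^{-2d-2}$. The geometric mean of these bounds is summable in $y$. The second assertion follows from (a) and Duhamel's formula.
\end{proof}

The next lemma is quasi-adiabatic continuation \cite{HW,BMNS}.

\begin{lem}\label{flow}
Let $G(s)$ be a path with gap at least $\gamma$, and let $f$ be a filter of width $\gamma$. The local unitaries $U(s)$ generated by $\cI_{G(s),f}(\dot G_x(s))$ map the ground state of $G(0)$ to that of $G(s)$, and
\begin{equation}\label{floweq}
\frac{d}{ds}\,U^*GU=U^*\,\cF_{G,f}(\dot G)\,U .
\end{equation}
\end{lem}

\begin{proof}
The derivative is $U^*(\dot G+\mathrm i[G,\cI_{G,f}(\dot G)])U$, so \eqref{floweq} follows from \eqref{filter}. Again by \eqref{filter}, it commutes with the ground state projection of $U^*GU$. By first-order perturbation theory, this projection is constant.
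\end{proof}

Finally, local unitaries can be approximated by circuits. The cutting procedure is that of \cite{HHKL}.

\begin{lem}\label{circuit}
Let $U$ be a local unitary. For each $R\in\mathbb N$ there is an even unitary $U_R$ such that conjugation by $U_R$ or $U_R^*$ enlarges supports by a distance of at most $2^{d+1}R$, and
\begin{equation}\label{approx}
\max_x\|U^*A_xU-U_R^*A_xU_R\|=O(R^{-\infty})\quad\text{for every local family }A .
\end{equation}
\end{lem}

\begin{proof}
If $L\le2R$, take $U_R=U$. Otherwise cut $\Lambda$ along the first coordinate into slabs of widths between $R$ and $2R$. Cutting instead at the midpoints of these slabs gives a second partition. Let $S(x)$ and $S'(x)$ be the slabs containing $x$ in the two partitions. For large $R$, one of them contains $B(x,R/5)$.

Let $D$ generate $U$, and let $U_1$ be generated by $\bE_{S(x)}D_x$. Then $U_1^*U$ is generated by the local family
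\[
Z_x=U_1^*\big(D_x-\bE_{S(x)}D_x\big)U_1 .
\]
If $S(x)\supseteq B(x,R/5)$, then $\|Z_x\|=O(R^{-\infty})$. Hence $\|Z_x-\bE_{S'(x)}Z_x\|=O(R^{-\infty})$ for every $x$. Let $U_2$ be generated by $\bE_{S'(x)}Z_x$. By Lemma~\ref{LR}, $U_1U_2$ approximates $U$ in the sense of \eqref{approx}, and both factors are local uniformly in $R$.

Repeat this for each factor along the remaining coordinates. If the terms of a generator are supported in the cells of some partition, its flow is a product over the cells, and the construction preserves this property. We end with $2^d$ factors, each of which is a product of even unitaries on disjoint boxes of side at most $2R$.
\end{proof}

\section{An Energy Inequality from Stability}\label{sec:stab}

Let $H$ be invertible, and let $\Omega,\Omega'$ be the ground states of $H,H'$. Both Hamiltonians have gap at least $\gamma$, and both states are even. Let $\pi_x\in\cA_{\{x\}}$ be the ground state projection of $H_x(0)$. It is an even minimal projection. We put
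\[
\Pi_X=\prod_{x\in X}\pi_x,\qquad n_x=1-\pi_x,\qquad \cN_X=\sum_{x\in X}n_x,\qquad\cN=\cN_\Lambda .
\]
The range of $\Pi_\Lambda$ is spanned by a product state $\Omega_0$. Let $\bV_X$ be the slice map with the state $\Omega_0$ on $X^c$, so that $\bV_X(A)\Omega_0=\Pi_{X^c}A\Omega_0$.

Lemma~\ref{flow} yields a local unitary $U$ with $U\Omega_0=\Omega\otimes\Omega'$. The operator $\cK=U\cN U^*$ counts excitations of the doubled system. On the two separate systems we define the local families
\[
K_x=\bS_{\Omega'}(Un_xU^*),\qquad K_x'=\bS_{\Omega}(Un_xU^*).
\]
They lie between $0$ and $1$ and have expectation zero, so $K_x\Omega=0$ and $K'_x\Omega'=0$. The aim of this section is the following inequality.

\begin{thm}\label{coercive}
If $H$ is invertible and stable, then $H-E+K'\ge2\delta\,\cK$ for a constant $\delta>0$.
\end{thm}

It follows at once from Lemmas~\ref{swap} and \ref{stab} below. We begin with a relative bound which is familiar from proofs of gap stability \cite{BHM,DS,H19}.

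\begin{lem}\label{rel}
\begin{itemize}
\item[(a)] If $w=w^*\in\cA_X$ and $w\Omega_0=0$, then $w\Pi_X=0$ and $\pm w\le\|w\|\,\cN_X$.
\item[(b)] If $W$ is a self-adjoint local family with $W_x\Omega_0=0$, then $\pm W\le C\|W\|_\infty^{1/2}\cN$.
\item[(c)] If $W$ is a self-adjoint local family of the original system with $W_x\Omega=0$, then $\pm W\le C\|W\|_\infty^{1/2}K$.
\end{itemize}
\end{lem}

\begin{proof}
Since $\Pi_X$ is minimal in $\cA_X$, we have $\Pi_Xw^2\Pi_X=\|w\Omega_0\|^2\,\Pi_X=0$. Together with $1-\Pi_X\le\cN_X$, this gives (a).

For (b), put $W_{x,0}=\bV_{\{x\}}W_x$ and $W_{x,r}=(\bV_{B(x,r)}-\bV_{B(x,r-1)})W_x$. These operators sum to $W_x$ and annihilate $\Omega_0$. Their norms are bounded both by $2\|W\|_\infty$ and by $C(1+r)^{-2d-4}$, hence by $C\|W\|_\infty^{1/2}(1+r)^{-d-2}$. Now apply (a) and use $\sum_x\cN_{B(x,r)}\le(2r+1)^d\cN$.

For (c), apply (b) to $U^*W_xU$, conjugate back, and apply $\bS_{\Omega'}$.
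\end{proof}

\begin{lem}\label{swap}
$\cK\le C(K+K')$.
\end{lem}

\begin{proof}
Take two copies $1,3$ of the original system and two copies $2,4$ of the auxiliary one. Subscripts indicate the copies on which an operator acts. The terms of $\cK_{12}$ annihilate $\Omega\otimes\Omega'\otimes\Omega\otimes\Omega'$. This state is the image of a product state under the local unitary $U_{14}U_{32}$. Lemma~\ref{rel}(b), applied to the fourfold system, therefore gives
\[
\cK_{12}\le C\,(\cK_{14}+\cK_{32}).
\]
Now apply the slice map with the state $\Omega\otimes\Omega'$ on the copies $3,4$.
\end{proof}

The next lemma is a converse to the usual stability argument, which deduces the stability of the gap from a relative bound.

\begin{lem}\label{stab}
If $H$ is stable, then $H-E\ge cK$ for a constant $c>0$.
\end{lem}

\begin{proof}
We would like to perturb $H$ by $-sK$, which leaves $\Omega$ an eigenvector. Since stability concerns only perturbations of finite range, we use $K_x^R=\bE_{B(x,R)}K_x$ instead. We write $\langle\,\cdot\,\rangle$ for the expectation in $\Omega$.

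\smallskip\noindent
a) Let $g$ be a filter of width $\gamma$ with $\hat g=1$ on $[-\gamma/2,\gamma/2]$. The family
\[
Z_x=\cF_{H,g}(K_x^R-K_x)-\langle K_x^R\rangle
\]
is local uniformly in $R$. It annihilates $\Omega$ by \eqref{filter}, and $\|Z\|_\infty=O(R^{-\infty})$. By Lemma~\ref{rel}(c) we can fix $R$ so that $Z\ge-K/2$.

\smallskip\noindent
b) Take $\eta\le\min\{1,\gamma/2\}$ as in Definition~\ref{defstable} for this $R$. Let $f\ge0$ be a filter of width $\eta$ with $f(0)>0$, for instance the normalized square of a suitable filter of width $\eta/2$. The path $G(s)=H-sK^R$, $0\le s\le\eta$, has gap at least $\eta$. Let $U_s$ be its flow from Lemma~\ref{flow}. Integrating \eqref{floweq} gives
\begin{equation}\label{integrated}
0\le U_s^*\big(G(s)-\inf\sigma(G(s))\big)U_s=H-E-\int_0^sY(u)\,du ,
\end{equation}
where
\[
Y_x(u)=\tilde Y_x(u)-\langle\tilde Y_x(u)\rangle,\qquad
\tilde Y_x(u)=U_u^*\,\cF_{G(u),f}(K_x^R)\,U_u .
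\]
The family $Y(u)$ is local and its terms annihilate $\Omega$.

\smallskip\noindent
c) Since $\hat f\hat g=\hat f$ and $f\ge0$, we have
\[
Y(0)=\cF_{H,f}(K+Z)\ge\tfrac12\cF_{H,f}(K).
\]
For $|t|\le1$, the family $e^{-\mathrm itH}K_xe^{\mathrm itH}$ is local and annihilates $\Omega$. Lemma~\ref{rel}(c) thus gives $K\le Ce^{\mathrm itH}Ke^{-\mathrm itH}$. The other values of $t$ contribute nonnegative operators to $\cF_{H,f}(K)$. Hence $Y(0)\ge2c_1K$ with a constant $c_1>0$.

\smallskip\noindent
d) By Lemma~\ref{LR} and Duhamel's formula, for every $t_1>0$,
\[
\|\tilde Y_x(u)-\tilde Y_x(0)\|\le C(t_1)\,u+2\int_{|t|>t_1}f(t)\,dt .
\]
Thus $\|Y(u)-Y(0)\|_\infty\to0$ uniformly as $u\to0$. By Lemma~\ref{rel}(c), there is a constant $s\in(0,\eta]$ with $Y(u)\ge c_1K$ for $u\le s$. Now \eqref{integrated} gives $H-E\ge c_1sK$.
\end{proof}

\section{Sums of Squares near a Product State}\label{sec:sos}

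In this section $\Omega_0$ is a product state as above. Given $R\in\mathbb N$, we put
\[
B_x=B(x,R),\qquad m=R^{d+1},\qquad \ell=3Rm .
\]
We cut each coordinate circle into intervals of lengths between $\ell$ and $2\ell$, and call their products \emph{blocks}. If $L<\ell$, there is a single block. The blocks form a torus $\bB$, again with the maximum metric. Let $b^+$ be the union of $b$ and its adjacent blocks. It contains every site within distance $\ell$ of $b$.

Sets of blocks are identified with their unions, but $|X|$ now counts blocks. Let $\sz(X)$ be the least cardinality of a connected set of blocks containing $X$. The function $\sz$ is monotone, it satisfies $\sz(X)\ge|X|$, and $\sz(X\cup Y)\le\sz(X)+\sz(Y)$ if $X\cap Y\ne\emptyset$. For an operator with a given expansion $A=\sum_{X\subseteq\bB}A_X$ into even terms $A_X\in\cA_X$, we define
\[
|A|_{a,b}=\sum_Xe^{a\,\sz(X\cup\{b\})}\|A_X\|,\qquad
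\|A\|_a=\max_b\sum_{X\ni b}e^{a\,\sz(X)}\|A_X\| .
\]
Since $\sz(X\cup\{b\})\ge\dist(b,b')$ for $b'\in X$, we have
\begin{equation}\label{anchor}
\Big\|\sum_bA^b\Big\|_a\le C\max_b|A^b|_{a+1,b}.
\end{equation}
In this section $C$ and $c$ depend only on $d,J,\delta$, while $C_R$ may also depend on $R$. We prove the following theorem.

\begin{thm}\label{sos}
Given $d$ and $J,\delta>0$, there are $p$ and $R_0$ such that the following holds for $R\ge R_0$. Let $G=\sum_x(w_x+v_x)$, with even self-adjoint $w_x,v_x\in\cA_{B_x}$ satisfying
\begin{equation}\label{hyp}
\|w_x\|\le J,\qquad w_x\Omega_0=0,\qquad W:=\sum_xw_x\ge\delta\cN,\qquad\|v_x\|\le R^{-p}.
\end{equation}
Then there are finitely many operators $A_{b,j}$ with
\[
G-\inf\sigma(G)=\sum_{b\in\bB}\sum_jA_{b,j}^*A_{b,j},\qquad \sum_j|A_{b,j}|_{2,b}^2\le C_R .
\]
\end{thm}

The terms $w_x$ need not be small, positive, or commuting. It is important for the application that the admissible size of $v_x$ is only polynomially small in the range $R$.

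The theorem is trivial if there is a single block, so we assume $L\ge\ell$. We also assume throughout that $R$ is large. The proof occupies the next four subsections.

\subsection{Preparation}

We first show that the global inequality $W\ge\delta\cN$ has a local explanation, at the price of halving $\delta$.

\begin{lem}\label{localize}
$W-\frac\delta2\cN=\sum_bP_b$ with even operators $0\le P_b\in\cA_{b^+}$ and $\|P_b\|\le C_R$.
\end{lem}

\begin{proof}
Let $Q$ run over the $|\Lambda|$ translates of a cube of $\ell^d$ sites, and put
\[
e_x=w_x-\ell^{-d}\sum_Q\bV_Q(w_x)\in\cA_{B_x}.
\]
Then $e_x\Omega_0=0$. The operator $\bV_Q(w_x)$ equals $w_x$ if $Q\supseteq B_x$, and it vanishes if $Q\cap B_x=\emptyset$. At least $(\ell-2R)^d$ cubes contain $B_x$, and at most $(\ell+2R)^d$ meet it. Hence $\|e_x\|\le\mu:=CR/\ell$. Since $\ell^{-d}\sum_Q\bV_Q(\cN)=\cN$,
\[
W-\tfrac\delta2\cN=\ell^{-d}\sum_Q\bV_Q(W-\delta\cN)+\sum_x\big(e_x+\mu\cN_{B_x}\big)
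+\big(\tfrac\delta2-\mu(2R+1)^d\big)\sum_xn_x .
\]
The terms of the first sum are nonnegative because $\bV_Q$ is a positive map. Those of the second sum are nonnegative by Lemma~\ref{rel}(a). The last coefficient is positive because $\mu R^d\le C/R$. Each term has norm at most $C_R$. We assign it to the block containing $x$ or the lowest corner of $Q$.
\end{proof}

\subsection{Estimation of the Semigroup}

Put $M=J(2R+1)^d$ and $\phi_x=J\cN_{B_x}-w_x$. By Lemma~\ref{rel}(a),
\begin{equation}\label{phi}
\phi_x\ge0,\qquad\phi_x\Pi_{B_x}=0,\qquad\sum_x\phi_x=M\cN-W .
\end{equation}
We fix the imaginary time $\beta=R$. For sets of blocks $X,Y$ we define
\begin{equation}\label{Theta}
G_X=M\cN_X+\sum_{x:\,B_x\subseteq X}(v_x-\phi_x),\qquad
\Theta_Y=\sum_{X\subseteq Y}(-1)^{|Y\setminus X|}e^{-\beta G_X}\,\Pi_{Y\setminus X}\in\cA_Y .
\end{equation}
Since $G_\bB=G$, M\"obius inversion gives
\begin{equation}\label{transfer}
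e^{-\beta G}=\sum_{Y\subseteq\bB}\Theta_Y\,\Pi_{Y^c}.
\end{equation}
A ball $B_x$ meets only mutually adjacent blocks. Hence $\Theta_{Y\cup Y'}=\Theta_Y\Theta_{Y'}$ if $Y$ and $Y'$ are disjoint and not adjacent.

The use of analyticity in the following proof is modeled on \cite{Yar}.

\begin{lem}\label{polymer}
Let $\epsilon=R^{-d(d+2)-1}$. If first $p$ and then $R$ are chosen large enough, then $\|\Theta_Y\|\le\epsilon^{|Y|}$ for all $Y$.
\end{lem}

\begin{proof}
a) \emph{Histories.} Expand $e^{-\beta G}$ in a Dyson series around $M\cN$. Before, between and after the vertices, insert the resolution of the identity by the projections $\Pi_{\Lambda\setminus\sigma}\prod_{x\in\sigma}n_x$, $\sigma\subseteq\Lambda$. The terms are labeled by \emph{histories}. A history consists of times $0<t_1<\dots<t_n<\beta$, a vertex $\phi_{x_i}$ or $-v_{x_i}$ at each time $t_i$, and the sets $\sigma_0,\dots,\sigma_n$ of excited sites on the intervening time intervals.

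If the weight of a history is not zero, then $\sigma_{i-1}$ and $\sigma_i$ agree outside $B_{x_i}$. At a $\phi$-vertex, moreover, both sets meet $B_{x_i}$, by \eqref{phi}.

The \emph{trace} of a history is the set of blocks which meet some $\sigma_i$ or some $B_{x_i}$. The histories with trace contained in $X$ sum to $e^{-\beta G_X}\Pi_{X^c}$. Therefore those with trace equal to $Y$ sum to $\Theta_Y\Pi_{Y^c}$, which has the same norm as $\Theta_Y$.

\smallskip\noindent
b) \emph{Three types of blocks.} Choose $Z\subseteq Y$ with $|Z|\ge5^{-d}|Y|$ such that the sets $b^+$, $b\in Z$, are disjoint. Consider a history with trace $Y$ and nonzero weight. Let $j_b$ and $j'_b$ be the numbers of its $\phi$-vertices and $v$-vertices with $x_i\in b^+$. Each $b\in Z$ is of exactly one of the types
\[
\text{(I)}\ \ j_b'\ge1,\qquad\text{(II)}\ \ j_b'=0,\ j_b\ge m,\qquad\text{(III)}\ \ j_b'=0,\ j_b<m .
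\]
We claim that for type (III) the set $b^+$ contains an excited site at all times.

Since $b$ belongs to the trace and $j_b'=0$, some $\sigma_i$ contains a site within distance $2R$ of $b$. Follow this site forward in time. It stays excited until it lies in the ball of a vertex. As long as the site is within distance $\ell-R$ of $b$, such a vertex is centered in $b^+$ and is thus a $\phi$-vertex. We can then pass to an excited site of the same ball, moving by at most $2R$. This happens at most $m-1$ times, so the distance from $b$ never exceeds $2Rm\le\ell-R$. The same argument applies backward in time. This proves the claim.

\smallskip\noindent
c) \emph{Complex couplings.} Fix a type for each $b\in Z$, and let $Z_3$ be the set of blocks of type (III). Put
\[
\rho=1+\frac{\delta}{2M},\qquad\Upsilon=\frac{R^p}{\beta(2\ell)^d}\ge2 .
\]
In $e^{-\beta G_X}\Pi_{X^c}$ we may replace $\cN_X$ by $\cN$. Next, for $b\in Z$ and $x\in b^+$, multiply $\phi_x$ by $z_b$ and $v_x$ by $y_b$, where $|z_b|\le\rho$ and $|y_b|\le\Upsilon$. Finally, subtract $\frac\delta2\sum_{b\in Z_3}(1-\Pi_{b^+})$, which is at most $\frac\delta2\cN$. Call the resulting operator $G_X(z,y)$. By \eqref{phi} and \eqref{hyp},
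\[
\operatorname{Re}G_X(z,y)\ge M\cN-\rho(M\cN-W)-\tfrac\delta2\cN-\frac{|X|}\beta
=\rho W-\delta\cN-\frac{|X|}\beta\ge-\frac{|X|}{\beta}.
\]
Hence the entire function
\[
F(z,y)=\sum_{X\subseteq Y}(-1)^{|Y\setminus X|}e^{-\beta G_X(z,y)}\,\Pi_{X^c}
\]
has norm at most $(1+e)^{|Y|}\le4^{|Y|}$ on this polydisc.

The function $F$ is again a sum over the histories with trace $Y$. Each weight is now multiplied by $\prod_{b\in Z}z_b^{j_b}y_b^{j_b'}$ and by $\prod_{b\in Z_3}e^{\delta t_b/2}$, where $t_b$ is the total time during which $b^+$ contains an excited site. If the exponents $(j_b,j_b')$ are of the fixed types, then $t_b=\beta$ for all $b\in Z_3$, by b). By Cauchy's estimate, the original weights with these exponents therefore sum to an operator of norm at most
\[
4^{|Y|}\,e^{-\delta\beta|Z_3|/2}\prod_{b\in Z}\rho^{-j_b}\Upsilon^{-j_b'} .
\]

\smallskip\noindent
d) \emph{Summation.} Summing over all exponents and types, we find $\|\Theta_Y\|\le4^{|Y|}\theta^{|Z|}$ with
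\[
\theta=\frac{\rho}{\rho-1}\Big(\frac1{\Upsilon-1}+\rho^{-m}+e^{-\delta\beta/2}\Big)
\le CR^d\big(R^{1+d(d+2)-p}+e^{-cR}\big).
\]
For large $p$ and $R$ we have $4\,\theta^{5^{-d}}\le\epsilon$.
\end{proof}

From now on $p$ is fixed as in the lemma and such that $R^{-p}\le\epsilon$. Note that $\ell^d\epsilon=3^d/R$.

\subsection{Estimation of the Ground State}

We use the exponential ansatz of coupled cluster theory, in the form employed in \cite{BDL}. Put $Q_X=\prod_{b\in X}(1-\Pi_b)$. Let $\cC_X$ consist of the even $T\in\cA_X$ with $T=Q_XT\Pi_X$, so that $\cC_\emptyset=\mathbb C$. Elements of $\cC_X$ and $\cC_Y$ have product zero if $X\cap Y\ne\emptyset$. Otherwise they commute, and their product lies in $\cC_{X\cup Y}$. Thus $\cC=\bigoplus_X\cC_X$ is a commutative Banach algebra with the norm $|T|=\sum_X\|T_X\|$. Its elements are always expanded into their components $T_X$.

The vectors $T_X\Omega_0$ are mutually orthogonal, and $\|T_X\Omega_0\|=\|T_X\|$. For every even $A$ there is a unique $[A]\in\cC$ with $[A]\Omega_0=A\Omega_0$, namely
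\begin{equation}\label{bracket}
[A]_X=Q_X\bV_X(A)\Pi_X,\qquad \|[A]_X\|=\|Q_X\Pi_{X^c}A\Omega_0\|\le\|A\| .
\end{equation}
If $A\in\cA_Y$, only sets $X\subseteq Y$ occur. We write $[A]'$ for $[A]$ without its scalar component, and $\cC'$ for the elements of $\cC$ whose scalar component vanishes.

We need the following standard form of the cluster expansion, see \cite{KP} and \cite[Ch.~5]{FV}. In a finite graph of bounded degree, call the nonempty connected sets \emph{polymers}. Two polymers are compatible if they are disjoint and not adjacent. Then
\begin{equation}\label{KP}
\sum_{\{\Gamma_i\}\text{ compatible}}\ \prod_i\zeta(\Gamma_i)
=\exp\sum_{\mathsf c}a(\mathsf c)\prod_{\Gamma\in\mathsf c}\zeta(\Gamma),
\qquad
\sum_{\mathsf c\text{ covering }u}|a(\mathsf c)|\,\epsilon_0^{|\mathsf c|}\le1 .
\end{equation}
Here $\mathsf c$ runs over the finite multisets of polymers with connected union, $|\mathsf c|=\sum_{\Gamma\in\mathsf c}|\Gamma|$, and $u$ is any vertex. The $a(\mathsf c)$ are combinatorial coefficients, and $\epsilon_0>0$ depends only on the maximal degree. The first formula is an identity of power series which converge absolutely for $|\zeta(\Gamma)|\le\epsilon_0^{|\Gamma|}$. It therefore also holds for weights in a commutative Banach algebra.

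\begin{lem}\label{cluster}
There is $T\in\cC'$ with $\|T\|_{11}\le C\epsilon$ such that $e^T\Omega_0$ is an eigenvector of $G$.
\end{lem}

\begin{proof}
Equip $\bB\times\{1,\dots,n\}$ with the maximum metric. For a subset $\Gamma$ with time slices $Y_1,\dots,Y_n$, put
\[
\zeta_j(\Gamma)=\big[\Theta_{Y_j}\Pi_{Y_j^c}\cdots\Theta_{Y_1}\Pi_{Y_1^c}\big]\in\cC,
\qquad\zeta=\zeta_n .
\]
The components of $\zeta_j(\Gamma)$ are labeled by subsets of $Y_j$. Thus $|\zeta(\Gamma)|\le(2\epsilon)^{|\Gamma|}$, by \eqref{bracket} and Lemma~\ref{polymer}. By \eqref{transfer}, $e^{-n\beta G}\Omega_0=\sum_\Gamma\zeta(\Gamma)\Omega_0$.

We claim that $\zeta_j(\Gamma\cup\Gamma')=\zeta_j(\Gamma)\zeta_j(\Gamma')$ if $\Gamma$ and $\Gamma'$ are disjoint and not adjacent. We use induction on $j$, starting from $\zeta_0=1$ and $Y_0=Y_0'=\emptyset$. Put
\[
A=\Theta_{Y_j}\Pi_{Y_{j-1}\setminus Y_j}\,\zeta_{j-1}(\Gamma),
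\]
so that $[A]=\zeta_j(\Gamma)$, and define $A'$ in the same way from $\Gamma'$. These even operators are supported in the disjoint sets $Y_j\cup Y_{j-1}$ and $Y_j'\cup Y_{j-1}'$. By the induction hypothesis and the factorization of $\Theta$,
\[
\zeta_j(\Gamma\cup\Gamma')\Omega_0=AA'\Omega_0=A[A']\Omega_0=[A'][A]\Omega_0 .
\]
This proves the claim.

Hence \eqref{KP} applies and shows that $e^{-n\beta G}\Omega_0$ is a multiple of $e^{T^{(n)}}\Omega_0$ with $T^{(n)}\in\cC'$. A cluster $\mathsf c$ contributes to $T_X^{(n)}$ only if it covers $X\times\{n\}$. In that case $\sz(X)\le|\mathsf c|$, because the projection of the cluster to $\bB$ is connected. Consequently,
\[
\|T^{(n)}\|_{11}\le\max_b\sum_{\mathsf c\text{ covering }(b,n)}|a(\mathsf c)|\,(2e^{11}\epsilon)^{|\mathsf c|}
\le\frac{2e^{11}\epsilon}{\epsilon_0}.
\]
As $n\to\infty$, the vector $e^{T^{(n)}}\Omega_0=e^{-n\beta G}\Omega_0/\langle\Omega_0|e^{-n\beta G}\Omega_0\rangle$ converges to an eigenvector of $G$. Let $T$ be a limit point of $T^{(n)}$.
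\end{proof}

We shall see below that this eigenvector is a ground state. First we replace $e^T$ by a unitary with the same kind of decay.

\begin{lem}\label{unitary}
There is an even unitary $\sU$ such that $\sU\Omega_0$ is a multiple of $e^T\Omega_0$. Moreover, for every expanded operator $A$, the operators $\sU^*A\sU-A$ and $\sU A\sU^*-A$ have expansions with
\[
|\sU^*A\sU-A|_{a,b}+|\sU A\sU^*-A|_{a,b}\le C\epsilon\,|A|_{a+1,b},\qquad0\le a\le8 .
\]
\end{lem}

\begin{proof}
a) Let $\tau=\|T\|_{11}\le\frac14$. For $0\le s\le1$, define a real-linear map on $\cC'$ by
\[
\cM_sS=[e^{-sT}S^*e^{sT}]' .
\]
We claim that
\begin{equation}\label{contraction}
|\cM_sS|_{10,b}\le\tau\,|S|_{10,b}.
\end{equation}
It suffices to consider $S\in\cC_X$ with $X\ne\emptyset$. The $T_Y$ with $Y\cap X=\emptyset$ commute with $S^*$ and cancel. Expand both exponentials in the remaining $T_Y$.

Since $S^*=\Pi_XS^*Q_X$, the element $[S^*T_{Y_1}\cdots T_{Y_n}]$ vanishes unless the sets $Y_i$ cover $X$. In that case $n\ge1$ and $\sum_i\sz(Y_i)\ge|X|$. The element then has a single component, labeled by $\bigcup_iY_i\setminus X$, of norm at most $\|S\|\prod_i\|T_{Y_i}\|$. Every factor $T_Y$ of either exponential meets $X$, so it adds at most $\sz(Y)$ to $\sz(X\cup\{b\})$. Furthermore,
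\[
\sum_{Y\cap X\ne\emptyset}e^{11\,\sz(Y)}\|T_Y\|\le\tau|X| .
\]
Thus the left exponential contributes a factor of at most $e^{\tau|X|}$, and the right one a factor of at most $e^{-|X|}(e^{\tau|X|}-1)$. Their product is at most $\tau|X|e^{-|X|/2}\le\tau$, which proves \eqref{contraction}.

\smallskip\noindent
b) Write $T=\sum_bT^b$ with $T^b=\sum_{X\ni b}T_X/|X|$, so that $|T^b|_{10,b}\le\tau$. Put
\[
S(s)=\sum_b\sum_{n\ge0}\cM_s^n\,T^b,\qquad\Xi(s)=S(s)-S(s)^* .
\]
By \eqref{contraction} and \eqref{anchor}, $\xi:=\sup_s\|\Xi(s)\|_9\le C\epsilon$. Since $S-\cM_sS=T$, there is a number $\lambda(s)$ with
\[
\Xi(s)\,e^{sT}\Omega_0=e^{sT}\big(S-\cM_sS-\lambda(s)\big)\Omega_0=(T-\lambda(s))\,e^{sT}\Omega_0 .
\]
The solution of $\dot\sU=\Xi\,\sU$, $\sU(0)=1$, is unitary, and by this identity it maps $\Omega_0$ to a multiple of $e^{sT}\Omega_0$. We take $\sU=\sU(1)$.

\smallskip\noindent
c) Expand $[\Xi,A]$ by assigning $[\Xi_Y,A_X]$ to $X\cup Y$. Only pairs with $X\cap Y\ne\emptyset$ contribute. Since $|X|e^{-\kappa|X|}\le(e\kappa)^{-1}$, we get
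\[
\big|[\Xi,A]\big|_{a,b}\le\frac{2\xi}{e\kappa}\,|A|_{a+\kappa,b},\qquad0\le a\le9,\quad\kappa>0 .
\]
Both conjugations are given by Dyson series of nested commutators. Using the last bound $n$ times with $\kappa=1/n$, we estimate the term of order $n$ by
\[
\frac1{n!}\Big(\frac{2\xi n}{e}\Big)^n|A|_{a+1,b}\le(2\xi)^n|A|_{a+1,b}.
\]
Summation over $n\ge1$ completes the proof.
\end{proof}

\subsection{Estimation of the Remainder}

\begin{proof}[Proof of Theorem \ref{sos}]
Let $E_G$ be the eigenvalue belonging to $e^T\Omega_0$. We write $\sU^*G\sU=W+\Phi$, with the remainder
\[
\Phi=\sum_b\Phi^b,\qquad
\Phi^b=\sum_{x\in b}\Big(v_x+\sU^*(w_x+v_x)\sU-(w_x+v_x)\Big).
\]
Since $w_x,v_x\in\cA_{b^+}$ for $x\in b$, Lemma~\ref{unitary} gives an expansion $\Phi^b=\sum_X\Phi^b_X$ with
\[
|\Phi^b|_{8,b}\le C\ell^d\epsilon\le C/R .
\]
Its terms may be taken self-adjoint. We have $\Phi\Omega_0=E_G\Omega_0$, that is, $[\Phi]=E_G$. Define
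\[
\Psi^b_X=\Phi^b_X-\langle\Omega_0|\Phi^b_X\Omega_0\rangle-[\Phi_X^b]'-\big([\Phi^b_X]'\big)^*\in\cA_X .
\]
Each $\Psi^b_X$ is self-adjoint and annihilates $\Omega_0$. Since $A\mapsto[A]$ is linear and $[\Phi]'=0$, we have $\sum_{b,X}\Psi_X^b=\Phi-E_G$. By \eqref{bracket}, $\|\Psi_X^b\|\le2^{|X|+1}\|\Phi_X^b\|$, so that $|\Psi^b|_{7,b}\le C/R$.

By \eqref{anchor}, $\sum_{b,X}\|\Psi_X^b\|\,\cN_X=\sum_x\mu_xn_x$ with $\mu_x\le C/R\le\delta/2$. Therefore
\[
\sU^*G\sU-E_G=\big(W-\tfrac\delta2\cN\big)
+\sum_{b,X}\big(\Psi_X^b+\|\Psi_X^b\|\,\cN_X\big)
+\sum_x\big(\tfrac\delta2-\mu_x\big)n_x .
\]
By Lemmas~\ref{localize} and \ref{rel}(a), the right side has the form $\sum_{b,X}P_X^b$ with even operators $0\le P_X^b\in\cA_X$. In particular, $E_G=\inf\sigma(G)$. As $\|\cN_X\|\le(2\ell)^d|X|$, we also have $|P^b|_{6,b}\le C_R$.

Finally, put $A_{b,X}=\sU\,(P_X^b)^{1/2}\,\sU^*$. Then $G-E_G=\sum_{b,X}A_{b,X}^*A_{b,X}$. By Lemma~\ref{unitary},
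\[
\sum_X|A_{b,X}|_{2,b}^2\le4\sum_Xe^{6\,\sz(X\cup\{b\})}\|P_X^b\|\le C_R .\qedhere
\]
\end{proof}

\section{Convergence of the Hierarchy}\label{sec:conv}

\subsection{Reduction to a Perturbation of a Product State}

Let $H$ be invertible and stable, with $U,K',\delta$ as in Section~\ref{sec:stab}. Let $U_R$ be the circuit of Lemma~\ref{circuit}. In view of part (ii) of Theorem~\ref{main}, we fix $r$ and treat all Hamiltonians
\[
H_t=H+t\sum_xA_x,\qquad A_x=A_x^*\in\cA_{B(x,r)}\ \text{even},\qquad\|A_x\|\le1,
\]
at once. We write $E(t)=\inf\sigma(H_t)$ and $K'^R=\sum_x\bE_{B(x,R)}K_x'$.

\begin{lem}\label{reduction}
There are constants $R$ and $t_0>0$ such that, for $|t|\le t_0$, the operator
\[
G=U_R^*\big(H_t-E+K'^R\big)U_R
\]
satisfies the hypotheses of Theorem~\ref{sos}, with $R_1=(2^{d+1}+1)R$ in place of $R$.
\end{lem}

\begin{proof}
Let $g$ be a filter of width $\gamma$. Following \cite[App.~D]{Kit}, put $\tilde H_x=\cF_{H,g}(H_x)-\langle\Omega|H_x\Omega\rangle$. This local family sums to $H-E$ and annihilates $\Omega$. Therefore
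\[
F_x=U^*(\tilde H_x+K_x')U
\]
is a local family annihilating $\Omega_0$, and $\sum_xF_x\ge2\delta\cN$ by Theorem~\ref{coercive}.

Put $w_x=\bV_{B(x,R_1)}F_x$. Then $w_x\Omega_0=0$ and $\|w_x\|\le J$, with a constant $J$ independent of $R$. The family $F_x-w_x$ is local uniformly in $R$, and its terms have norm $O(R^{-\infty})$. By Lemma~\ref{rel}(b), $\sum_xw_x\ge\delta\cN$ for large $R$.

Next we truncate the $\tilde H_x$ without changing their sum. By \eqref{filter},
\[
\tilde H_x=H_x-\langle\Omega|H_x\Omega\rangle+\sum_yj_{xy},\qquad
j_{xy}=\cI_{H,g}\big(\mathrm i[H_y,H_x]\big)=-j_{yx},
\]
and $j_{xy}=0$ if $\dist(x,y)>2r_0$. Define $\hat H_x$ by replacing $j_{xy}$ with $\bE_{B(x,R)\cap B(y,R)}\,j_{xy}$. This preserves the antisymmetry, so $\sum_x\hat H_x=H-E$. Moreover, $\|\hat H_x-\tilde H_x\|=O(R^{-\infty})$.

For $R\ge\max\{r,r_0\}$, the operators
\[
v_x=U_R^*\big(\hat H_x+tA_x+\bE_{B(x,R)}K_x'\big)U_R-w_x
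\]
lie in $\cA_{B(x,R_1)}$, and $G=\sum_x(w_x+v_x)$. By \eqref{approx}, $\|v_x\|\le|t|+O(R^{-\infty})$. The numbers $p$ and $R_0$ of Theorem~\ref{sos} do not depend on $R$. Hence we can fix $R$ so large that $R_1\ge R_0$ and $\|v_x\|\le|t|+\frac12R_1^{-p}$. We take $t_0=\frac12R_1^{-p}$.
\end{proof}

\subsection{Estimation of the Truncation Error}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Theorem~\ref{sos} to the operator $G$ of Lemma~\ref{reduction}. The block length $\ell$ is now a constant. Let $\varphi$ be a ground state of $K'^R$ of definite parity, and define the positive unital map
\[
\bT(A)=\bS_\varphi(U_RAU_R^*).
\]
Since $H_t$ and $K'^R$ act on different systems, $\inf\sigma(G)=E(t)-E+\inf\sigma(K'^R)$. Thus
\begin{equation}\label{final}
H_t-E(t)=\bT\big(G-\inf\sigma(G)\big)=\sum_{b,j}\bT(A_{b,j}^*A_{b,j}).
\end{equation}
Choose a site $x_b$ in each block $b$. The circuit enlarges supports by less than $\ell$. Hence, for a set of blocks $X$,
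\begin{equation}\label{support}
\begin{gathered}
\bT(\cA_X)\text{ is supported in a connected set which contains }x_b\\
\text{and has at most }(6\ell)^d\,\sz(X\cup\{b\})\text{ sites},
\end{gathered}
\end{equation}
and the same is true of $U_R\cA_XU_R^*$.

\smallskip\noindent
\emph{Part (iii).} Take $t=0$. Put $P_{x_b}=\sum_j\bT(A_{b,j}^*A_{b,j})$, and $P_x=0$ at all other sites. The decay follows from \eqref{support} and $|A^*A|_{2,b}\le|A|_{2,b}^2$. The $P_x$ are nonnegative and their sum annihilates $\Omega$, so each of them does.

\smallskip\noindent
\emph{Part (i).} Let $\omega$ fulfill the connected conditions of level $k$. Put $n=\lfloor k/(2(6\ell)^d)\rfloor$, and choose $k_0$ so that $n\ge3^d$. We cannot apply $\omega$ to the terms of \eqref{final}, since their degrees are too high. We therefore define a linear functional $\bar\omega$ on all operators of the doubled system. For a monomial $u$, let $Z(u)$ be the set of blocks meeting its support, and put
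\[
\bar\omega(u)=\begin{cases}\omega(\bT u)&\text{if }\sz(Z(u))\le2n,\\ 0&\text{otherwise.}\end{cases}
\]
If $\sz(Z)\le2n$, then $\bar\omega=\omega\circ\bT$ on $\cA_Z$, and this is a state by \eqref{support}. In particular,
\[
\bar\omega\big(G-\inf\sigma(G)\big)=\omega(H_t)-E(t).
\]
For any $X$ and $A\in\cA_X$, the part of $A$ made up of monomials with $Z(u)=Z$ is $\sum_{Y\subseteq Z}(-1)^{|Z\setminus Y|}\bE_YA$. Its norm is at most $2^{|Z|}\|A\|$. Summing over $Z\subseteq X$ gives
\begin{equation}\label{three}
|\bar\omega(A)|\le3^{|X|}\|A\|,\qquad A\in\cA_X .
\end{equation}

Now let $A=\sum_XA_X$ be one of the $A_{b,j}$, and let $A^<$ be the sum of its terms with $\sz(X\cup\{b\})\le n$. All terms of $(A^<)^*A^<$ are supported in sets with $\sz\le2n$. By \eqref{slice} and \eqref{support}, $\bT((A^<)^*A^<)$ is a sum of squares $P^*P$ with $P\in\cV_{x_b,k}$. Hence $\bar\omega((A^<)^*A^<)\ge0$. The other terms of $A^*A$ are estimated by \eqref{three}, which yields
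\[
\bar\omega(A^*A)\ge-2\,(3e^{-2})^n\,|A|_{2,b}^2 .
\]
Since $3e^{-2}<1$, summation over $b$ and $j$ gives
\begin{equation}\label{energy}
\omega(H_t)\ge E(t)-Ce^{-ck}|\Lambda|,\qquad|t|\le t_0 .
\end{equation}
For $t=0$ this is (i).

\smallskip\noindent
\emph{Part (ii).} We may assume that the $A_x$ are self-adjoint. After changing their signs, we may also assume that $\langle\Omega|A_x\Omega\rangle\ge\omega(A_x)$ for all $x$. By stability, we can decrease $t_0$ so that $H_t$ is uniformly gapped for $|t|\le t_0$. By Lemmas~\ref{flow} and \ref{LR}(c), the ground state expectation of each $A_x$ is then Lipschitz in $t$, with a uniform constant. Since $E'(t)$ is the sum of these expectations,
\[
E(t)\ge E+t\sum_x\langle\Omega|A_x\Omega\rangle-Ct^2|\Lambda| .
\]
Together with \eqref{energy} and $\omega(H)\le E+\eps|\Lambda|$, this gives, for $0<t\le t_0$,
\[
\frac1{|\Lambda|}\sum_x\big|\omega(A_x)-\langle\Omega|A_x\Omega\rangle\big|
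\le\frac{\eps+Ce^{-ck}}t+Ct .
\]
Choose $t=(\eps+e^{-ck})^{1/2}$. If this exceeds $t_0$, the assertion is trivial, because the left side is at most $2$.
\end{proof}

\subsection{A Gap Alone Does Not Suffice}

The following example is built on Grigoriev's lower bound for parity constraints \cite{Gri}.

\begin{thm}\label{counter}
In $d=2$ there is an invertible Hamiltonian of finite range, with gap at least $1$, such that $E-E_k\ge1$ whenever $5\le k<L/4$.
\end{thm}

\begin{proof}
Each site $x$ carries three orbitals. Their occupation numbers are $u_x$ and $z_e$, where $e$ runs over the two nearest-neighbor edges leaving $x$ in the positive directions. For a set $S$ of edges, put $s_S=\prod_{e\in S}(1-2z_e)$. For $X\subseteq\Lambda$, let $\partial X$ be its edge boundary. Put $\chi(X)=-1$ if $0\in X$, and $\chi(X)=1$ otherwise. Consider the diagonal Hamiltonian of degree $10$,
\[
H=-u_0+2\sum_{\{x,y\}\text{ edge}}(u_x-u_y)^2
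+\sum_xu_x\big(1-\chi(\{x\})\,s_{\partial\{x\}}\big)
+\sum_x(1-u_x)\sum_{e\ni x}z_e .
\]
The vacuum has energy $0$, and every other configuration has energy at least $1$. This is clear unless $u\equiv1$. In that case one of the numbers $\chi(\{x\})s_{\partial\{x\}}$ equals $-1$, because their product is $-1$. So $E=0$, and the straight path from the particle number operator to $H$ has gap at least $1$.

Let $S$ be a set of fewer than $L$ edges. If $S$ is not an edge boundary, put $\lambda(s_S)=0$. Otherwise, some row and some column contain no edge of $S$. All such rows and columns lie on the same side of $S$, since each row meets each column. Let $X(S)$ be the other side, and put $\lambda(s_S)=\chi(X(S))$.

If $S,S'$ are boundaries with $|S|+|S'|<L$, then some row avoids both. Hence $X(S\triangle S')=X(S)\triangle X(S')$ and $\lambda(s_Ss_{S'})=\lambda(s_S)\lambda(s_{S'})$. Now consider the matrix $\lambda(s_Ss_{S'})$, indexed by the sets of at most $k$ edges. It is block diagonal, two sets lying in the same block if they differ by a boundary. In the block of $S_0$ its entries are $\lambda(s_Ss_{S_0})\lambda(s_{S_0}s_{S'})$, because $4k<L$. The matrix is therefore positive semidefinite.

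For $A\in\cP_{2k}$, let $\omega(A)$ be $\lambda$ applied to the diagonal part of $A$ at $u\equiv1$. Every $P\in\cP_k$ can be written as $\sum_I\prod_{i\in I}(c_i+c_i^*)\,f_I$, where the $f_I$ are polynomials of degree at most $k$ in the occupation numbers. The diagonal part of $P^*P$ is $\sum_I|f_I|^2$, so $\omega$ fulfills \eqref{level}. Finally, $\lambda(s_{\partial\{x\}})=\chi(\{x\})$ gives $\omega(H)=-1$.
\end{proof}

\section{Summary}

Stability of the gap forces the energy to dominate the number of excitations (Theorem~\ref{coercive}). After a circuit of finite depth, this inequality yields an exact sum of squares whose terms decay exponentially in the size of their support (Theorem~\ref{sos}). The connected conditions of level $k$ see all but an exponentially small part of it, so every functional fulfilling them obeys
\[
\omega(H)\ge E-Ce^{-ck}|\Lambda| .
\]
It remains to draw the algorithmic conclusion.

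\begin{proof}[Proof of Corollary \ref{poly}]
There are $e^{O(k)}$ connected sets of at most $k$ sites containing a given site. Thus $\cV_{x,k}$ has a basis of $e^{O(k)}$ monomials $u_i$. The connected conditions say that the $|\Lambda|$ matrices $\omega(u_i^*u_j)$ are positive semidefinite.

The unknowns are the values of $\omega$ on monomials, and they have modulus at most $1$. For the normalized trace, all these matrices are the identity. Hence the feasible set contains a ball of radius $e^{-O(k)}$ around a known point. The ellipsoid method \cite{GLS} therefore finds a feasible $\omega$, with $\omega(H)$ within $\eps'$ of the minimum, in time polynomial in $|\Lambda|$, $e^k$ and $\log(1/\eps')$.

Take $k$ to be a large multiple of $\log(2|\Lambda|/\eps)$, and take $\eps'$ to be a small multiple of $\eps^2/|\Lambda|$. By Theorem~\ref{main}(i) and (ii), which we proved for the connected conditions, $\omega(H)$ and each single $\omega(A_x)$ are then within $\eps$ of their ground state values. Odd observables have ground state expectation zero.
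\end{proof}

\begin{rem}
The auxiliary system, the path and the circuit appear only in the proof. The semidefinite program is built from $H$ alone, and its minimum is a lower bound to $E$ whether or not the hypotheses hold. The degree of the polynomial in Corollary~\ref{poly} depends on the constants in the hypotheses.
\end{rem}

\end{document}
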